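\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{dfn}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Holonomies of closed geodesics determine hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_0$ be a closed oriented hyperbolic manifold of dimension at least three, and let $X$ be a closed negatively curved manifold with the same fundamental group. We prove that either $X$ is homothetic to $X_0$, or the holonomies of corresponding closed geodesics in $X$ and $X_0$ are asymptotically independent. In particular, the marked holonomies, without any knowledge of lengths, determine a hyperbolic metric up to scale among all negatively curved metrics.

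We also show that $X$ is homothetic to $X_0$ as soon as their frame flows are topologically orbit equivalent. No pinching is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SO(n,1)^\circ$ with $n\ge 3$, let $\G<G$ be a torsion-free cocompact lattice, and put $X_0=\G\ba\mathbb H^n$. The oriented frame bundle of $X_0$ is $\G\ba G$, and its unit tangent bundle is $\G\ba G/M$ with $M=\SO(n-1)$. Let $X$ be a closed connected smooth Riemannian manifold of negative sectional curvature, given with an isomorphism $\pi_1(X)\simeq\G$. Being homotopy equivalent to $X_0$, it is orientable and of dimension $n$; we fix an orientation.

A primitive conjugacy class $[\gamma]$ of $\G$ is represented by one oriented closed geodesic in $X$ and one in $X_0$. Parallel transport of the normal space around these geodesics gives two conjugacy classes in $M$, the \emph{holonomies} $h(\gamma)$ and $h_0(\gamma)$. Write $\ell(\gamma)$ for the length in $X$, and set
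$$\cG(T):=\{[\gamma]\text{ primitive}:\ \ell(\gamma)\le T\}.$$
Densities of sets of conjugacy classes are taken along $\cG(T)$ as $T\to\infty$.

Holonomies on a closed hyperbolic manifold are equidistributed for the Haar probability measure $dm$ of $M$, by Parry and Pollicott \cite{PP1} and Sarnak and Wakayama \cite{SW}. Margulis, Mohammadi and Oh \cite{MMO} extended this to Zariski dense geometrically finite groups. The limiting law thus retains nothing of the manifold. The purpose of this paper is to show that the function $\gamma\mapsto h_0(\gamma)$ retains the whole metric.

\begin{thm}\label{m1}
Suppose that $\tr h(\gamma)=\tr h_0(\gamma)$ for all $[\gamma]$, or only for a set of $[\gamma]$ of positive upper density. Then the isomorphism $\pi_1(X)\simeq\G$ is induced by a homothety $X\to X_0$.

The same conclusion holds if $|\tr h(\gamma)-\tr h_0(\gamma)|\le 1$ for all $[\gamma]$.
\end{thm}

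The corresponding statement for lengths is the marked length spectrum rigidity of locally symmetric spaces, due to Hamenst\"adt \cite{Ha} and based on the work of Besson, Courtois and Gallot \cite{BCG}. Butt, Erchenko, Humbert, Lefeuvre and Wilkinson \cite{BEHLW} proved a local result near hyperbolic metrics for determinants of Poincar\'e maps. Ceki\'c and Lefeuvre \cite{CL} studied the recovery of a connection from its holonomies along closed geodesics; there the metric is fixed and known. To our knowledge, Theorem \ref{m1} is new even for metrics $C^\infty$-close to the hyperbolic one.

Theorem \ref{m1} is a consequence of the following joint distribution theorem.

\begin{thm}\label{m2}
Suppose that $X$ does not have constant curvature. Then for all continuous class functions $\psi,\psi_0$ on $M$,
$$\sum_{[\gamma]\in\cG(T)}\psi(h(\gamma))\,\psi_0(h_0(\gamma))
=\Big(\int_M\psi_0\,dm\Big)\sum_{[\gamma]\in\cG(T)}\psi(h(\gamma))+o(\#\cG(T))$$
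as $T\to\infty$.
\end{thm}

If the frame flow of $X$ is ergodic, the classes $h(\gamma)$ are themselves equidistributed (\cite{PP1}; see \cite{Wu} for a version with an error term). Ergodicity holds for odd $n\ne7$ by Brin and Gromov \cite{BG}, and under strict quarter pinching by Zhang and Zhang \cite{ZZ}. In these cases Theorem \ref{m2} says that the pairs $(h(\gamma),h_0(\gamma))$ equidistribute in $M\times M$. For two non-conjugate Kleinian groups, related independence results come from Zariski density in $G\times G$; see Chow and Oh \cite{CO}. No such algebraic argument is available in variable curvature.

For $n=3$ the holonomies are angles $\vartheta(\gamma),\vartheta_0(\gamma)\in\R/2\pi\mathbb Z$. The angle $\vartheta_0(\gamma)$ is twice the argument of the larger eigenvalue of $\gamma\in\operatorname{PSL}_2(\mathbb C)$.

\begin{cor}\label{m3}
Let $n=3$ and suppose that $X$ is not homothetic to $X_0$. For any two arcs $I,I_0\subset\R/2\pi\mathbb Z$,
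$$\lim_{T\to\infty}\frac{\#\{[\gamma]\in\cG(T):\vartheta(\gamma)\in I,\ \vartheta_0(\gamma)\in I_0\}}{\#\cG(T)}=\frac{|I|\,|I_0|}{4\pi^2}.$$
\end{cor}

The geodesic flows of $X$ and $X_0$ are always topologically orbit equivalent, as Gromov observed \cite{Gr}. Frame flows behave in the opposite way.

\begin{thm}\label{m4}
Let $X'$ be a closed oriented negatively curved manifold. Suppose that some homeomorphism from its oriented frame bundle to $\G\ba G$ sends orbits of the frame flow onto orbits of the frame flow. Then $X'$ is homothetic to $X_0$.
\end{thm}

The homeomorphism is not required to preserve time, to respect the action of $M$, or to have any regularity. Other characterizations of hyperbolic metrics through frame flows and invariant foliations are due to Beaufort \cite{Be}, Besson, Courtois and Hersonsky \cite{BCH}, and Gogolev \cite{Go}. Our theorems concern real hyperbolic $X_0$ only. We do not know their analogues for the other rank one spaces, or for two metrics of variable curvature.

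\medskip

All of these results come from Theorem \ref{main}. It says that if some nontrivial part of the hyperbolic parallel transport can be realized in a \emph{smooth} bundle over the geodesic flow of $X$, then $X$ has constant curvature.

To prove it, we compute in two ways the rotation $\Delta(x,y)$ of a frame around a thin quadrilateral with an unstable side $x$ and a stable side $y$. In hyperbolic geometry, its leading term is the wedge product of the horospherical coordinates of $x$ and $y$. In $X$, we show that along the fastest Lyapunov directions its leading term has the shape
$$(\text{linear in }x,\ \text{arbitrary in }y)+(\text{arbitrary in }x,\ \text{linear in }y);$$
this is the effective quadrilateral lemma \ref{quad}. Ruelle's inequality guarantees that the error in the second computation is smaller than the leading term of the first. Ergodicity of the hyperbolic frame flow then forces the horospherical coordinates to be linear. This gives a measurable invariant conformal structure, and two theorems of Butler \cite{Bu1,Bu2} finish the proof.

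The idea of extracting regularity from matching data on quadrilaterals is due to Gogolev and Rodriguez Hertz \cite{GRH1,GRH2}. Their results on contact flows assume bunching or a three-dimensional phase space. The ``arbitrary'' coefficients above are relatives of the templates of Tsujii and Zhang \cite{TZ}. Wu \cite{Wu} also describes the holonomy of a rectangle by functions that are smooth in one variable at a time, in order to prove exponential mixing.

\section{Preliminaries}

Let $Y=\mathrm T^1(X)$, with geodesic flow $\phi_t$, strong bundles $E^u,E^s$ and strong foliations $W^u,W^s$. We pass to universal covers without changing notation, and write $p^\pm$ for the endpoints at infinity of $p\in Y$.

Let $A=\{a_t\}<G$ induce the hyperbolic frame flow by right translation. Parametrize the horospherical subgroups $N^\pm=\{n^\pm(\mathbf u):\mathbf u\in\R^{n-1}\}$ so that
$$a_{-t}n^\pm(\mathbf u)a_t=n^\pm(e^{\pm t}\mathbf u),\qquad mn^\pm(\mathbf u)m^{-1}=n^\pm(m\mathbf u)\quad(m\in M).$$

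\subsection{The orbit equivalence}
There are a H\"older homeomorphism $\Theta:Y\to\G\ba G/M$ and a positive H\"older function $r$ on $Y$ such that
$$\Theta(\phi_tp)=\Theta(p)a_{\alpha(p,t)},\qquad\alpha(p,t)=\int_0^tr(\phi_sp)\,ds.$$
On endpoints, $\Theta$ induces the equivariant identification of the two boundaries at infinity (\cite{Gr}, \cite[Chapter 19]{KH}).

Let $\mu$ be the $\phi_t$-invariant probability measure for which $\Theta_*(r\mu)$ is proportional to the hyperbolic Liouville measure. It is the equilibrium state of $-(n-1)r$, and it is ergodic. By Abramov's formula its entropy is $(n-1)\bar r$, where $\bar r=\int r\,d\mu$.

Let $\chi_1$ be the largest Lyapunov exponent of $\mu$. The smallest is $-\chi_1$, since the flow preserves a contact form. Ruelle's inequality \cite{Ru1} bounds the entropy by $(n-1)\chi_1$, so
\begin{equation}\label{ruelle}
\chi_1\ge\bar r .
\end{equation}

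\subsection{Extensions and quadrilaterals}
An \emph{extension} is a Hermitian vector bundle over $Y$ together with a fiberwise unitary flow covering $\phi_t$. An \emph{intertwiner} is a continuous bundle map between extensions which commutes with the flows.

Let $(E,\Psi_t)$ be a smooth extension of rank $d$, and let $P$ be its unitary frame bundle. The group $H=\R\times\mathrm U(d)$ acts on $P$, with $\R$ acting by $\Psi_t$. The map $\Psi_1$ commutes with $H$ and is partially hyperbolic:
$$\mathrm TP=\hat E^u\oplus\hat E^c\oplus\hat E^s,$$
where $\hat E^c$ is tangent to the $H$-orbits. The bundles $\hat E^u,\hat E^s$ are H\"older. They are tangent to foliations $\hat W^u,\hat W^s$ with uniformly smooth leaves, which project diffeomorphically to the leaves of $W^u,W^s$ (\cite{BP}, \cite{HPS}). Following these leaves gives unitary \emph{transport maps} $E_p\to E_{p'}$ for $p'\in W^u(p)$ or $p'\in W^s(p)$.

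Next let $\sigma$ be a finite-dimensional unitary representation of $M$. Let $V_\sigma$ be the pullback by $\Theta$ of the associated bundle over $\G\ba G/M$. It is a H\"older extension, whose flow $\Pi_t$ over $p$ is hyperbolic parallel transport for time $\alpha(p,t)$. Its transport maps identify a frame $g$ over $\Theta(p)$ with the frame over $\Theta(p')$ that lies in $gN^+A$ if $p'\in W^u(p)$, and in $gN^-A$ if $p'\in W^s(p)$. We write $\cN$ for the real bundle obtained in this way from the standard representation $\R^{n-1}$.

Let $x\in W^u(p)$ and $y\in W^s(p)$ with $x^+\ne y^-$. The geodesic from $y^-$ to $x^+$ carries one point $z'\in W^s(x)$ and one point $z\in W^u(y)$. For $F=E$ or $F=V_\sigma$, let
$$\Delta_F(p;x,y):F_p\to F_p$$
be the result of transport around the loop $p\to x\to z'\to z\to y\to p$, where the step $z'\to z$ uses the flow.

\begin{lem}\label{int}
Let $\sigma$ be irreducible and let $J:V_\sigma\to E$ be a nonzero intertwiner. Then $J$ is a constant multiple of a fiberwise isometric embedding, and
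$$J_p\,\Delta_{V_\sigma}(p;x,y)=\Delta_E(p;x,y)\,J_p.$$
\end{lem}
\begin{proof}
The section $J^*J$ corresponds to a continuous $A$-invariant, $M$-equivariant function on $\G\ba G$. It is constant because $A$ has a dense orbit, and scalar by Schur's lemma.

For $p'\in W^s(p)$, consider the difference between $J$ followed by transport and transport followed by $J$. Its norm is unchanged when $(p,p')$ is replaced by $(\phi_tp,\phi_tp')$. It tends to $0$ as $t\to+\infty$ by uniform continuity, so it vanishes. The same holds for $W^u$.
\end{proof}

Let $g$ be a frame over $\Theta(p)$. For $x\in W^u(p)$ there is a unique $\mathbf u$ with $\Theta(x)\in gn^+(\mathbf u)AM$. The vector $\omega^u_p(x)\in\cN_p$ with coordinates $\mathbf u$ in the frame $g$ does not depend on $g$, and it vanishes only for $x=p$. Define $\omega_p^s(y)$ for $y\in W^s(p)$ in the same way, using $n^-$. Then
\begin{equation}\label{omega}
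\omega^u_{\phi_tp}(\phi_tx)=e^{\alpha(p,t)}\Pi_t\omega_p^u(x),\qquad
\omega^s_{\phi_tp}(\phi_ty)=e^{-\alpha(p,t)}\Pi_t\omega_p^s(y).
\end{equation}
We regard $\mathbf u\wedge\mathbf v=\mathbf u\mathbf v^{t}-\mathbf v\mathbf u^{t}$ as an element of $\mathfrak{so}(n-1)$.

\begin{lem}\label{hyp}
There is $c_0\neq0$ such that, for $\mathbf u=\omega^u_p(x)$ and $\mathbf v=\omega^s_p(y)$ with $|\mathbf u||\mathbf v|$ small,
$$\Delta_{V_\sigma}(p;x,y)=I+c_0\,d\sigma(\mathbf u\wedge\mathbf v)+O(|\mathbf u|^2|\mathbf v|^2).$$
If $\sigma$ is nontrivial, then $\|d\sigma(\mathbf u\wedge\mathbf v)\|\gg|\mathbf u\wedge\mathbf v|$.
\end{lem}
\begin{proof}
In the frame $g$ we have $\Delta_{V_\sigma}=\sigma(m(\mathbf u,\mathbf v))$, where $m(\mathbf u,\mathbf v)\in M$ is defined by
$$n^-(\mathbf v)^{-1}n^+(\mathbf u)\in N^+A\,m(\mathbf u,\mathbf v)\,N^-.$$
The map $m$ is analytic near the origin. Conjugation by $A$ gives $m(e^t\mathbf u,e^{-t}\mathbf v)=m(\mathbf u,\mathbf v)$. Hence we may assume $|\mathbf u|=|\mathbf v|$, and only terms of bidegree $(k,k)$ occur in the Taylor series. The term of bidegree $(1,1)$ is the $\operatorname{Lie}(M)$-component of $[\log n^+(\mathbf u),\log n^-(\mathbf v)]$, which is a nonzero constant times $\mathbf u\wedge\mathbf v$.

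If $\sigma$ is nontrivial, the kernel of $d\sigma$ is a proper ideal, since $M$ is connected. The only nonzero proper ideals of $\mathfrak{so}(n-1)$ are the self-dual and anti-self-dual parts of $\mathfrak{so}(4)$. They contain no nonzero decomposable element. The lower bound follows by compactness.
\end{proof}

\subsection{Conformal structures}
We will use the following results of Butler.

\begin{thm}\label{butler}
\begin{enumerate}
\item \cite{Bu2} Consider a mixing two-sided subshift of finite type, with the equilibrium state of a H\"older function. A measurable conformal structure invariant under a H\"older $\operatorname{SL}_k(\R)$-cocycle over it agrees almost everywhere with a continuous invariant conformal structure.
\item \cite[Theorem 1.1]{Bu1} A closed negatively curved manifold of dimension at least three has constant curvature if, for every closed geodesic, all eigenvalues of the return map on $E^u$ have the same modulus.
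\end{enumerate}
\end{thm}

\begin{cor}\label{conf}
Suppose that $E^u$ or $E^s$ has a measurable $D\phi_t$-invariant conformal structure, defined on an invariant set of full $\mu$-measure. Then $X$ has constant curvature.
\end{cor}
\begin{proof}
The differential of the contact form puts $E^u$ and $E^s$ in invariant duality, so we may assume that the structure is on $E^u$. Code $\phi_t$ by a H\"older suspension over a mixing subshift of finite type. Then $\mu$ corresponds to the equilibrium state of a H\"older function \cite{BR}.

Choose an oriented H\"older trivialization of $E^u$ over the subshift, and normalize the derivative of the return map to have determinant one. By Theorem \ref{butler}(1), this cocycle preserves a continuous conformal structure. Some multiple of every closed geodesic is coded by a periodic point, so Theorem \ref{butler}(2) applies.
\end{proof}

\section{Effective quadrilateral lemma}

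This section does not involve $X_0$. Fix a smooth extension $E$, and let $\Lambda=\log\max\|D\phi_1\|$.

For $x\in W^u(q)$, let $d^u(q,x)$ be the distance in the leaf. If it is less than a fixed small constant, let $\log_q^u x$ be the $E^u(q)$-component of $\exp_q^{-1}x$; otherwise put $\log^u_qx=0$. Define $d^s$ and $\log^s$ likewise.

\begin{dfn}\rm
Let $x\in W^u(q)$ and $\xi\in E^u(q)$. We call $(x,\xi)$ an \emph{unstable $(\chi,K)$-pair at $q$} if, for all integers $j\ge0$,
$$d^u(\phi_{-j}q,\phi_{-j}x)\le Ke^{-\chi j},\qquad
\big|\log^u_{\phi_{-j}q}(\phi_{-j}x)-D\phi_{-j}\xi\big|\le Ke^{-2\chi j}.$$
\emph{Stable} pairs $(y,\eta)$ are defined in the same way, with $\phi_j$ in place of $\phi_{-j}$.
\end{dfn}

\begin{lem}[Effective quadrilateral lemma]\label{quad}
There is $\theta>0$, depending only on $X$ and $E$, with the following property. Let $0<\chi\le\Lambda$ and $K\ge1$. Let $T$ be an integer which is large in terms of $\chi$ and $K$, and let $p\in Y$.

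Take at most $K$ unstable $(\chi,K)$-pairs $(x_i,\xi_i)$ at $\phi_Tp$, and at most $K$ stable $(\chi,K)$-pairs $(y_k,\eta_k)$ at $p$. Let $c_i,d_k\in[-K,K]$ satisfy
$$\sum_ic_i\xi_i=0,\qquad\sum_kd_k\eta_k=0.$$
Then
$$\Big\|\sum_{i,k}c_id_k\big(\Delta_E(p;\phi_{-T}x_i,y_k)-I\big)\Big\|\ll e^{-(1+\theta)\chi T},$$
where the implied constant does not depend on $p$, $T$ or the pairs.
\end{lem}

\begin{proof}
Let $0<\beta\le1/2$ be a H\"older exponent of $\hat E^u$ and $\hat E^s$. Let $\nu>0$ be such that $D\Psi_j|_{\hat E^s}$ and $D\Psi_{-j}|_{\hat E^u}$ have norm $\ll e^{-\nu j}$. Put
$$\kappa=\min\Big(\frac14,\frac{\nu}{2\Lambda}\Big),\quad j_0=\lfloor\kappa T\rfloor,\quad j_1=T-j_0,\quad\rho=e^{-\chi j_0},\quad\lambda=e^{-\chi T}.$$
Then
\begin{equation}\label{scales}
\lambda\le\rho^4\qquad\text{and}\qquad e^{-\nu(j_1-j_0)}\le\rho .
\end{equation}
We first consider one unstable pair $(x,\xi)$ and one stable pair $(y,\eta)$. The index $j$ ranges over $[j_0,j_1]$. There are four steps.

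\medskip\noindent{\bf Step 1: Coordinates.}
Fix a frame $\hat p\in P$ over $p$. Let $\hat x\in\hat W^u(\hat p)$ and $\hat y\in\hat W^s(\hat p)$ lie over $\phi_{-T}x$ and $y$. Use exponential charts of $P$ centered at the points $\Psi_j\hat p$. In these charts $\Psi_1$ becomes a sequence of maps $F_j$ fixing $0$, with uniformly bounded derivatives up to order three. Put $L_j=DF_j(0)$ and $Q_j=D^2F_j(0)$. Superscripts $u,c,s$ denote components in the splitting at $\Psi_j\hat p$, which $L_j$ preserves.

Let $a_j$ and $b_j$ be the coordinates of $\Psi_j\hat x$ and $\Psi_j\hat y$. The definition of a pair gives
\begin{equation}\label{ab}
|a_j|\ll e^{-\chi(T-j)}\le\rho,\qquad|b_j|\ll e^{-\chi j}\le\rho,\qquad|a_j||b_j|\ll\lambda .
\end{equation}
In particular $|a_{j_0}|,|b_{j_1}|\ll\lambda/\rho$. The leaves are uniformly smooth, so we also have
\begin{equation}\label{lin}
a_j=A_j\xi+O(e^{-2\chi(T-j)}),\qquad b_j=B_j\eta+O(e^{-2\chi j}).
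\end{equation}
Here $A_j$ is $D\phi_{j-T}$ followed by the lift to $\hat E^u$, and $B_j$ is $D\phi_j$ followed by the lift to $\hat E^s$. These linear maps do not depend on the pairs.

By transversality at time $j_0$, there are $\hat z\in\hat W^u(\hat y)$, $\hat z'\in\hat W^s(\hat x)$ and $\mathbf c\in\operatorname{Lie}(H)$ such that $\hat z=\hat z'\exp\mathbf c$. Moreover $|\mathbf c|\ll\rho$, and at time $j_0$ both points are within leaf distance $O(\rho)$ of $\Psi_{j_0}\hat y$ and $\Psi_{j_0}\hat x$ respectively. Let $\mathbf c'$ be the $\mathfrak u(d)$-component of $\mathbf c$. In the frame $\hat p$,
\begin{equation}\label{delta}
\Delta_E(p;\phi_{-T}x,y)=\exp(-\mathbf c').
\end{equation}

Let $z_j$ and $z_j'$ be the coordinates of $\Psi_j\hat z$ and $\Psi_j\hat z'$. Since $\hat z'$ lies on the stable leaf of $\hat x$ and $H$ commutes with $\Psi_1$, both are $O(\rho)$ for all $j\in[j_0,j_1]$. Furthermore
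\begin{equation}\label{zz}
z_j-z_j'=\zeta_j(\mathbf c)+O(\rho|\mathbf c|),
\end{equation}
where $\zeta_j:\operatorname{Lie}(H)\to\hat E^c$ is the infinitesimal action at $\Psi_j\hat p$. Define $\pi_j(w)=\zeta_j^{-1}(w^c)$. These maps are uniformly bounded, and $\pi_{j+1}L_j=\pi_j$.

We will study the mixed difference
$$w_j:=z_j-a_j-b_j,\qquad\mathsf W:=\max\big(|\mathbf c|,\ \max_j|w_j|\big)\ll\rho.$$

\medskip\noindent{\bf Step 2: A boundary value problem.}
We have $w_{j+1}=F_j(a_j+b_j+w_j)-F_j(a_j)-F_j(b_j)$. Taylor's formula and \eqref{ab} give
$$F_j(a_j+b_j)-F_j(a_j)-F_j(b_j)=Q_j(a_j,b_j)+O(\rho\lambda).$$
Hence
\begin{equation}\label{rec}
w_{j+1}=L_jw_j+Q_j(a_j,b_j)+O(\rho\lambda+\rho\mathsf W).
\end{equation}

At time $j_0$, the local unstable leaf through $b_{j_0}$ consists of points
$$b_{j_0}+v+Sv+O(|v|^2),\qquad v\in\hat E^u,$$
where $S:\hat E^u\to\hat E^c\oplus\hat E^s$ is linear. By H\"older continuity, $\|S\|\ll\rho^\beta$. The map $S$ depends on $y$ \emph{but not on $x$}.

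The point $z_{j_0}$ lies on this leaf, with $v=a^u_{j_0}+w^u_{j_0}$. The point $a_{j_0}$ lies on the unstable leaf of the origin, so $a_{j_0}=a_{j_0}^u+O(|a_{j_0}|^2)$. By \eqref{scales}, $|a_{j_0}|^2\ll\rho^2\lambda$. Therefore
\begin{equation}\label{left}
w^c_{j_0}+w^s_{j_0}=Sa^u_{j_0}+Sw^u_{j_0}+O(\rho^2\lambda+\rho\mathsf W).
\end{equation}

At time $j_1$, the point $z'_{j_1}$ lies on the local stable leaf through $a_{j_1}$. The slope of this leaf at $a_{j_1}$ is a linear map $S':\hat E^s\to\hat E^u\oplus\hat E^c$ with $\|S'\|\ll\rho^\beta$. It depends on $x$ \emph{but not on $y$}. The same argument, together with \eqref{zz}, gives
\begin{equation}\label{right}
w^u_{j_1}+w^c_{j_1}=\zeta_{j_1}(\mathbf c)+S'b^s_{j_1}+S'w^s_{j_1}+O(\rho^2\lambda+\rho\mathsf W).
\end{equation}

\medskip\noindent{\bf Step 3: Bounds for the solution.}
Solve the unstable component of \eqref{rec} backward from $j_1$, and the other two components forward from $j_0$. Since $|Q_j(a_j,b_j)|\ll\lambda$, we obtain
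\begin{equation}\label{sol}
\begin{aligned}
|w_j^u|&\ll e^{-\nu(j_1-j)}|w^u_{j_1}|+\lambda+\rho\mathsf W,\\
|w_j^s|&\ll e^{-\nu(j-j_0)}|w^s_{j_0}|+\lambda+\rho\mathsf W,\\
|w_j^c|&\ll|w^c_{j_0}|+T(\lambda+\rho\mathsf W).
\end{aligned}
\end{equation}
By \eqref{left} and \eqref{right}, each of $w^c_{j_0}$, $w^s_{j_0}$, $w^u_{j_1}$ and $w^c_{j_1}-\zeta_{j_1}(\mathbf c)$ is $O(\rho^{\beta-1}\lambda+\rho^\beta\mathsf W)$. Consequently
$$\mathsf W\ll\rho^{\beta-1}\lambda+T\lambda+(\rho^\beta+T\rho)\mathsf W.$$
As $\rho$ is exponentially small in $T$, the last term can be absorbed, and
\begin{equation}\label{W}
\mathsf W\ll\rho^{\beta-1}\lambda .
\end{equation}
Returning to \eqref{sol} and using \eqref{scales}, we get the better bounds
\begin{equation}\label{ends}
|w^u_{j_0}|,\ |w^s_{j_1}|\ll\rho\mathsf W+\lambda\ll\lambda .
\end{equation}

\medskip\noindent{\bf Step 4: The rotation.}
Apply $\pi_{j+1}$ to \eqref{rec} and sum over $j_0\le j<j_1$. Evaluate the two boundary terms by \eqref{left} and \eqref{right}. In view of \eqref{W} and \eqref{ends}, this yields
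$$\mathbf c=\pi_{j_0}Sa^u_{j_0}-\pi_{j_1}S'b^s_{j_1}+\sum_{j_0\le j<j_1}\pi_{j+1}Q_j(a_j,b_j)+O(T\rho^\beta\lambda).$$
Substituting \eqref{lin} changes each summand by $O(\rho\lambda)$ and each boundary term by $O(\rho^2\lambda)$. Thus
\begin{equation}\label{sep}
\mathbf c=\pi_{j_0}SA_{j_0}\xi-\pi_{j_1}S'B_{j_1}\eta+\sum_{j_0\le j<j_1}\pi_{j+1}Q_j(A_j\xi,B_j\eta)+O(T\rho^\beta\lambda).
\end{equation}
The first term is linear in $\xi$, with coefficients independent of $x$. The second is linear in $\eta$, with coefficients independent of $y$. The third is bilinear, with coefficients independent of both.

Now apply \eqref{sep} to the pairs $(x_i,\xi_i)$ and $(y_k,\eta_k)$, multiply by $c_id_k$, and sum. All three terms cancel. By \eqref{delta}, \eqref{W} and \eqref{scales},
$$\Delta_E-I=-\mathbf c'+O(|\mathbf c|^2),\qquad|\mathbf c|^2\ll\rho^2\lambda.$$
So the sum in the lemma is $O(T\rho^\beta\lambda)$, and we may take $\theta=\beta\kappa/2$.
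\end{proof}

\section{Rigidity results for intertwiners $V_\sigma\to E$}

The goal of this section is the following theorem.

\begin{thm}\label{main}
Let $\sigma$ be a nontrivial irreducible representation of $M$, and let $E$ be a smooth extension of the geodesic flow of $X$. If there is a nonzero intertwiner $V_\sigma\to E$, then $X$ has constant curvature.
\end{thm}

\subsection{Linear coordinates on the fastest leaves}
Define
$$W^{uu}(p)=\Big\{x\in W^u(p):\limsup_{j\to\infty}\tfrac1j\log d^u(\phi_{-j}p,\phi_{-j}x)\le-\chi_1\Big\},$$
and define $W^{ss}(p)$ symmetrically. We restrict $p$ to an invariant Borel set of full $\mu$-measure on which two properties hold.

First, $W^{uu}(p)\neq\{p\}$ and $W^{ss}(p)\ne\{p\}$. This is the stable manifold theorem \cite{Ru2} for the extremal exponents. Second, Oseledets regularity gives, for every $\e>0$,
\begin{equation}\label{temp}
\|D\phi_{k}(\phi_mp)\|\ll_{p,\e}e^{(\chi_1+\e)|k|+\e|m|}\qquad(k,m\in\mathbb Z).
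\end{equation}

\begin{lem}\label{xi}
For $x\in W^{uu}(p)$, the limit
$$\xi_p(x):=\lim_{j\to\infty}D\phi_j\big(\log^u_{\phi_{-j}p}(\phi_{-j}x)\big)\in E^u(p)$$
exists, and $\xi_{\phi_tp}(\phi_tx)=D\phi_t\,\xi_p(x)$ for all $t\in\R$. For every $0<\chi<\chi_1$, there is $K$ such that $(x,\xi_p(x))$ is an unstable $(\chi,K)$-pair at $p$.

The symmetric statements hold for $y\in W^{ss}(p)$, and define $\eta_p(y)\in E^s(p)$.
\end{lem}
\begin{proof}
Put $v_j=\log^u_{\phi_{-j}p}(\phi_{-j}x)$ and $e_j=v_j-D\phi_1v_{j+1}$. For fixed $t$ and nearby points $q,q'$ on an unstable leaf,
\begin{equation}\label{taylor}
\log^u_{\phi_tq}(\phi_tq')=D\phi_t\log^u_qq'+O(d^u(q,q')^2).
\end{equation}
Hence $|e_j|\ll e^{-2(\chi_1-\e)j}$. By \eqref{temp}, the series $\sum_jD\phi_je_j$ converges for small $\e$, so the limit exists. By \eqref{temp} again,
$$|v_j-D\phi_{-j}\xi_p(x)|=\Big|\sum_{m\ge j}D\phi_{m-j}e_m\Big|\ll e^{-(2\chi_1-3\e)j}.$$
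This gives the claim about pairs. For the equivariance, apply \eqref{taylor} at $\phi_{-j}p$. The error term is still exponentially small after $D\phi_j$ is applied.
\end{proof}

We compare these coordinates with the horospherical ones through the linear relation
$$R^u(p):=\operatorname{span}_\R\{(\xi_p(x),\omega_p^u(x)):x\in W^{uu}(p)\}\subset E^u(p)\oplus\cN_p.$$
Its failure to be a graph is measured by
$$\mathcal D^u(p):=\{\mathbf u\in\cN_p:(0,\mathbf u)\in R^u(p)\}.$$
Define $R^s(p)$ and $\mathcal D^s(p)$ in the same way from $\eta_p$ and $\omega^s_p$.

By \eqref{omega} and Lemma \ref{xi}, the family $R^u$ is invariant under $D\phi_t\oplus e^{\alpha}\Pi_t$, and $R^s$ is invariant under $D\phi_t\oplus e^{-\alpha}\Pi_t$. These families, and the sets $Y_K$ below, are obtained from Borel sets by projections. They are therefore analytic, and in particular $\mu$-measurable.

\begin{lem}\label{irr}
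A measurable $\Pi_t$-invariant family of subspaces of $\cN$ is either zero almost everywhere or equal to $\cN$ almost everywhere.
\end{lem}
\begin{proof}
Such a family gives a measurable $A$-invariant, $M$-equivariant map from $\G\ba G$ to the set of subspaces of $\R^{n-1}$. By Moore's ergodicity theorem, this map is constant almost everywhere for the Haar measure. Its value is an $M$-invariant subspace, and $M$ acts irreducibly on $\R^{n-1}$ because $n\ge3$.
\end{proof}

\subsection{Vanishing of the defect}

\begin{prop}\label{defect}
Under the hypotheses of Theorem \ref{main}, either $\mathcal D^u=0$ almost everywhere or $\mathcal D^s=0$ almost everywhere.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{irr}, $\mathcal D^u=\mathcal D^s=\cN$ almost everywhere. Let $\theta$ be as in Lemma \ref{quad}, and fix $\chi$ with
\begin{equation}\label{chi}
\chi<\chi_1<(1+\theta)\chi .
\end{equation}

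Let $Y_K$ be the set of $q\in Y$ for which $\cN_q$ has an orthonormal basis, each of whose vectors can be written in both of the forms
\begin{equation}\label{rel}
\sum_ic_i\,\omega^u_q(x_i)\ \text{ with }\sum_ic_i\xi_i=0,\qquad
\sum_kd_k\,\omega^s_q(y_k)\ \text{ with }\sum_kd_k\eta_k=0.
\end{equation}
Here the $(x_i,\xi_i)$ are unstable $(\chi,K)$-pairs at $q$, and the $(y_k,\eta_k)$ are stable ones. We require that each sum have at most $K$ terms, and that all $|c_i|$, $|d_k|$, $|\omega_q^u(x_i)|$ and $|\omega^s_q(y_k)|$ be at most $K$.

By Lemma \ref{xi}, the union of the $Y_K$ has full measure. Fix $K$ with $\mu(Y_K)>0$. By the theorems of Poincar\'e and Birkhoff, there is $p\in Y_K$ such that $\phi_Tp\in Y_K$ for infinitely many positive integers $T$, and $\alpha_T:=\alpha(p,T)$ satisfies $\alpha_T/T\to\bar r$.

Fix a basis vector $\mathbf v\in\cN_p$, written in the second form of \eqref{rel}. For each return time $T$, choose a basis vector $\mathbf u\in\cN_{\phi_Tp}$ such that the angle between the lines spanned by $\Pi_T^{-1}\mathbf u$ and $\mathbf v$ is at least $\pi/4$. This is possible since $\dim\cN\ge2$. Write $\mathbf u$ in the first form of \eqref{rel}.

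By \eqref{omega},
$$\omega^u_p(\phi_{-T}x_i)=e^{-\alpha_T}\Pi_T^{-1}\omega^u_{\phi_Tp}(x_i).$$
Lemma \ref{hyp} therefore gives
$$\sum_{i,k}c_id_k\big(\Delta_{V_\sigma}(p;\phi_{-T}x_i,y_k)-I\big)
=c_0e^{-\alpha_T}d\sigma\big(\Pi_T^{-1}\mathbf u\wedge\mathbf v\big)+O(e^{-2\alpha_T}).$$
For large $T$, this has norm $\gg e^{-\alpha_T}$. On the other hand, Lemmas \ref{int} and \ref{quad} show that its norm is $\ll e^{-(1+\theta)\chi T}$. Hence $\bar r\ge(1+\theta)\chi$. Together with \eqref{chi} this gives $\bar r>\chi_1$, contradicting \eqref{ruelle}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Suppose that $\mathcal D^u=0$ almost everywhere; the other case is symmetric. Then $R^u(p)$ is the graph of a linear map $B_p$ from a subspace of $E^u(p)$ to $\cN_p$.

The image of $B_p$ contains $\omega^u_p(W^{uu}(p))$, so it is nonzero. These images form a $\Pi_t$-invariant family, so $B_p$ is onto by Lemma \ref{irr}. Since $\dim E^u=\dim\cN$, the map $B_p$ is defined on all of $E^u(p)$ and is an isomorphism. The invariance of $R^u$ now reads
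$$B_{\phi_tp}\circ D\phi_t=e^{\alpha(p,t)}\,\Pi_t\circ B_p .$$
As $\Pi_t$ is an isometry, the pullback by $B_p$ of the inner product of $\cN_p$ is a measurable invariant conformal structure on $E^u$. Corollary \ref{conf} completes the proof.\qed

\section{Asymptotic distribution of pairs of holonomies}

To pass from periodic orbits to intertwiners, we use the Chebotarev theorem of Parry and Pollicott, one representation at a time. An \emph{eigensection} of an extension $(F,\Phi_t)$ is a nonzero continuous section $u$ such that
$$\Phi_tu(p)=e^{iat}u(\phi_tp)\quad\text{for some $a\in\R$ and all $p,t$}.$$

\begin{thm}[{\cite{PP1}, \cite[Chapter 8]{PP2}}]\label{cheb}
Let $F$ be a H\"older extension with no eigensection. Let $\Phi_\gamma$ be its return map over the closed geodesic of $[\gamma]$. Then
$$\sum_{[\gamma]\in\cG(T)}\tr\Phi_\gamma=o(\#\cG(T)).$$
\end{thm}

We recall why this is the relevant hypothesis. The $L$-function of $F$ is analytic and nonzero on the closed half-plane $\operatorname{Re}s\ge h_{\rm top}$, unless a twisted transfer operator has the eigenvalue $1$ on the boundary line. An eigenvector gives a section which is measurable for the Bowen--Margulis measure and satisfies the equation above. Such a section is continuous by Liv\v sic regularity \cite{PP3}. If there is none, the Wiener--Ikehara theorem gives the estimate.

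\medskip
\noindent{\bf Proof of Theorem \ref{m2}.}
By the Peter--Weyl theorem, we may assume that $\psi$ and $\psi_0$ are irreducible characters. We may also assume that $\psi_0$ is nontrivial, since otherwise there is nothing to prove.

Let $E$ be the smooth extension associated with the frame bundle of $X$ whose return maps have traces $\psi(h(\gamma))$. Let $\sigma$ be the irreducible representation for which the return maps of $V_\sigma$ have traces $\overline{\psi_0(h_0(\gamma))}$. The return maps of the H\"older extension $\operatorname{Hom}(V_\sigma,E)$ then have traces $\psi(h(\gamma))\psi_0(h_0(\gamma))$.

An eigensection of $\operatorname{Hom}(V_\sigma,E)$ becomes a nonzero intertwiner $V_\sigma\to E$ once the flow on $E$ is multiplied by a suitable factor $e^{-iat}$. The modified flow is still smooth and unitary. Since $X$ does not have constant curvature, Theorem \ref{main} shows that there is no eigensection. Now apply Theorem \ref{cheb}.\qed

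\medskip
\noindent{\bf Proof of Theorem \ref{m1} and Corollary \ref{m3}.}
If $X$ has constant curvature, Mostow rigidity shows that $\pi_1(X)\simeq\G$ is induced by a homothety. So suppose that it does not.

By Theorem \ref{m2}, every weak limit of the distributions of $(\tr h(\gamma),\tr h_0(\gamma))$ over $\cG(T)$ is a product measure on $\R^2$ with second factor $\tr_*m$. This factor has no atoms, because the trace is a nonconstant analytic function on the connected group $M$. The diagonal is therefore a closed null set for every limit. Hence the classes with $\tr h(\gamma)=\tr h_0(\gamma)$ have density zero.

The support of $\tr_*m$ is an interval of length at least $4$. So the open set $\{(s,t):|s-t|>1\}$ has positive measure for every limit, and some $[\gamma]$ satisfies $|\tr h(\gamma)-\tr h_0(\gamma)|>1$. This proves Theorem \ref{m1}.

For $n=3$, the angles $\vartheta(\gamma)$ are equidistributed by \cite{BG} and \cite{PP1}. Corollary \ref{m3} then follows from Theorem \ref{m2}.\qed

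\medskip
\noindent{\bf Proof of Theorem \ref{m4}.}
Write $X=X'$, let $\mathcal F$ be its oriented frame bundle, and let $f:\mathcal F\to\G\ba G$ be the homeomorphism. Comparing dimensions gives $\dim X=n$.

The group $\pi_1(\mathcal F)$ is an extension of the torsion-free group $\pi_1(X)$ by $\pi_1(\SO(n))=\mathbb Z/2$, and similarly for $\G\ba G$. Hence $f$ induces an isomorphism $\pi_1(X)\simeq\G$, and it lifts to an equivariant map between the frame bundles of the universal covers. Let $\Theta$ be the orbit equivalence associated with this isomorphism.

By cocompactness, the lifts of $f$ and $\Theta$ project to maps into $\mathbb H^n$ which are a bounded distance apart. Therefore $f$ sends a frame orbit over the geodesic of $p$ to a frame orbit over the geodesic of $\Theta(p)$. By connectedness, $f$ preserves the direction of all orbits or reverses that of all. In the second case, compose $f$ with right multiplication by an element of $G$ which normalizes $AM$ and inverts $A$.

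For a frame $\hat p\in\mathcal F$ over $p$, slide $f(\hat p)$ along its orbit until it lies over $\Theta(p)$. This defines a continuous map
$$f':\mathcal F\to\Theta^*(\G\ba G)$$
which covers the identity of $Y$ and commutes with the flows.

Fix a nontrivial irreducible representation $\sigma$ of $M$ and a nonzero linear form $l$ on its space. A vector $v\in(V_\sigma)_p$ defines a continuous function on the fiber $\mathcal F_p$, whose value at $\hat p$ is $l$ applied to the coordinates of $v$ in the frame $f'(\hat p)$. For some $v$ this function is nonzero.

For an irreducible representation $\tau$ of $M$, the $\tau$-isotypic subspaces of the spaces $L^2(\mathcal F_p)$ form a smooth extension $E$. Projecting the functions above orthogonally to these subspaces gives an intertwiner $V_\sigma\to E$. By the Peter--Weyl theorem, it is nonzero for some $\tau$. Theorem \ref{main} shows that $X$ has constant curvature, and Mostow rigidity completes the proof.\qed

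\begin{thebibliography}{BEHLW}

\bibitem[Be]{Be} L.-B. Beaufort, \emph{On Kanai's conjecture for frame flows over negatively curved manifolds}, arXiv:2509.09500.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[BCH]{BCH} G. Besson, G. Courtois and S. Hersonsky, \emph{Rigidity of flat holonomies}, arXiv:2308.14136.

\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem[BG]{BG} M. Brin and M. Gromov, \emph{On the ergodicity of frame flows}, Invent. Math. 60 (1980).

\bibitem[BP]{BP} M. Brin and Ya. Pesin, \emph{Partially hyperbolic dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

\bibitem[Bu1]{Bu1} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. 109 (2018); arXiv:1501.05997.

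\bibitem[Bu2]{Bu2} C. Butler, \emph{Measurable rigidity of the cohomological equation for linear cocycles over hyperbolic systems}, Israel J. Math. 227 (2018).

\bibitem[BEHLW]{BEHLW} K. Butt, A. Erchenko, T. Humbert, T. Lefeuvre and A. Wilkinson, \emph{Marked Poincar\'e rigidity near hyperbolic metrics}, arXiv:2510.11399.

\bibitem[CL]{CL} M. Ceki\'c and T. Lefeuvre, \emph{The holonomy inverse problem}, J. Eur. Math. Soc.

\bibitem[CO]{CO} M. Chow and H. Oh, \emph{Jordan and Cartan spectra in higher rank with applications to correlations}, preprint (2023).

\bibitem[Go]{Go} A. Gogolev, \emph{Rigidity from the strong unstable foliation for higher-dimensional Anosov and partially hyperbolic flows}, arXiv:2609.38787.

\bibitem[GRH1]{GRH1} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for higher dimensional contact Anosov flows}, arXiv:2206.06449.

\bibitem[GRH2]{GRH2} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity}, arXiv:2210.02295.

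\bibitem[Gr]{Gr} M. Gromov, \emph{Three remarks on geodesic dynamics and fundamental group}, Enseign. Math. 46 (2000).

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem[MMO]{MMO} G. Margulis, A. Mohammadi and H. Oh, \emph{Closed geodesics and holonomies for Kleinian manifolds}, Geom. Funct. Anal. 24 (2014).

\bibitem[PP1]{PP1} W. Parry and M. Pollicott, \emph{The Chebotarov theorem for Galois coverings of Axiom A flows}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem[PP2]{PP2} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

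\bibitem[PP3]{PP3} W. Parry and M. Pollicott, \emph{The Liv\v sic cocycle equation for compact Lie group extensions of hyperbolic systems}, J. London Math. Soc. 56 (1997).

\bibitem[Ru1]{Ru1} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem[Ru2]{Ru2} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).

\bibitem[SW]{SW} P. Sarnak and M. Wakayama, \emph{Equidistribution of holonomy about closed geodesics}, Duke Math. J. 100 (1999).

\bibitem[TZ]{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).

\bibitem[Wu]{Wu} W. Wu, \emph{Exponential mixing of frame flows in negative curvature}, arXiv:2612.32366.

\bibitem[ZZ]{ZZ} H. Zhang and S. Zhang, \emph{Pinching and tensorial rigidity for ergodicity of frame flows}, arXiv:2608.09600.

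\end{thebibliography}

\end{document}
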